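\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$L^2$ Ricci bounds in all dimensions]{Regular coordinates and compactness\\ under $L^2$ Ricci bounds in all dimensions}
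\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $L^2$-bound on the negative part of the Ricci curvature gives a compactness theory for noncollapsed Riemannian manifolds with boundary in every dimension $n\geq3$. For $n\geq5$ this bound lies below the scale-invariant exponent $n/2$. Noncollapsing is expressed by a Sobolev inequality. At the boundary we assume a trace inequality and an $L^3$-bound on the negative part of the second fundamental form.

We construct almost Euclidean coordinates of uniform size away from sets of small measure. We deduce that every sequence of such manifolds subconverges to an $n$-dimensional rectifiable Riemannian space, with convergence of metrics, volumes and spectra. If a lower Ricci bound and convexity of the boundary hold up to errors tending to zero in these norms, and the spectral gap does not close, then the limit is a noncollapsed $\RCD$ space. The main tool is a Li--Yau inequality averaged over the base point of the heat kernel.
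\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent We address the following question.\\

\emph{In dimension three, an $L^2$-bound on the Ricci curvature of a noncollapsed manifold yields coordinates of uniform size and a compactness theorem. Does this survive in high dimensions, where the $L^2$-norm of curvature grows when one zooms in?}\\

It does, in every dimension, if sets of small measure are disregarded. Here is a first version of our result; see Section \ref{secprecise} for the precise statements. We write $\Theta$ for the second fundamental form of the boundary, with $\Theta\geq0$ in the convex case. For a symmetric $2$-tensor $T$, let $T_-\geq0$ be the negative part of its lowest eigenvalue.

\begin{theorem}[Regular coordinates and compactness, version 1]\label{thmv1}
For $n\geq3$ and $\La\geq1$, let $\MM(n,\La)$ be the class of smooth compact connected Riemannian $n$-manifolds $(M,g)$, with possibly empty boundary, such that
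\begin{equation}\label{hypcurv}
\vol(M)+\int_M\Ric_-^2+\int_{\pr M}\Theta_-^3\leq\La
\end{equation}
and, for all smooth functions $u$,
\begin{equation}\label{hypsob}
\|u\|^2_{L^{2n/(n-2)}(M)}\leq\La\|u\|^2_{H^1(M)},\qquad
\|u\|_{L^1(\pr M)}\leq\La\|u\|_{W^{1,1}(M)}.
\end{equation}
\begin{enumerate}
\item {\bf Regular coordinates.} For $\ep>0$ there is $r=r(n,\La,\ep)>0$ with the following property. To each point $x$ of $M\in\MM(n,\La)$ outside a set of volume $\ep$ one can associate a chart whose image $\Omega\subset B(0,r)\subset\R^n$ has measure at least $(1-\ep)|B(0,r)|$, and in which
\[
(1-\ep)\delta_{ab}\leq g_{ab}\leq(1+\ep)\delta_{ab},\qquad r^{2-n}\int_\Omega|\pr g|^2\leq\ep.
\]
In this chart, the heat kernel based at $x$ at time $r^2$ is the Euclidean one up to a factor $1\pm\ep$.
\item {\bf Compactness.} Every sequence in $\MM(n,\La)$ subconverges to a rectifiable Riemannian space of dimension $n$. The metric coefficients, the volumes, and all Neumann eigenvalues and eigenfunctions converge.
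\item {\bf Higher regularity of the limit.} Suppose that along the sequence $\int_M(\Ric-Kg)_-^2+\int_{\pr M}\Theta_-^3\to0$ for some $K\in\R$, and that the first nonzero eigenvalue stays away from zero. Then the limit is a noncollapsed $\RCD(K,n)$ space.
\end{enumerate}
\end{theorem}

Under integral curvature bounds, results of this kind are known
\begin{itemize}
\item for exponents $p>n/2$, see \cite{Yang,Petersen,PW,TZ} and, with boundary, \cite{Czimek},
\item for $p=n/2$ and the full curvature tensor, see \cite{CHL,JW,LL}.
\end{itemize}
The exponent in Theorem \ref{thmv1} does not depend on the dimension. We are not aware of an earlier theorem that produces Riemannian limits from an exponent below $n/2$ without an additional pointwise, Kato-type or K\"ahler hypothesis. For $n\geq5$ the charts must be allowed to have holes, and the Sobolev inequality cannot be replaced by the volume radius bound used in \cite{Czimek}; see Remark \ref{remexamples}.

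One reason to single out the $L^2$-norm is that geometry often supplies it. On a closed K\"ahler manifold of any dimension, $\int|\Ric|^2$ is determined by the Calabi energy and by cohomological data \cite{Calabi}. Theorem \ref{thmv1} therefore applies to every family of K\"ahler metrics for which these quantities, the volume and the Sobolev constant are bounded. By comparison, the orbifold compactness theorem for extremal metrics in \cite{CW} needs an $L^{n/2}$-bound on the full curvature.

\subsection{Convergence theory under integral curvature bounds}

Anderson \cite{Anderson} developed Cheeger--Gromov convergence under two-sided Ricci bounds, and \cite{AKKLT} treats manifolds with boundary. Yang \cite{Yang} and Petersen \cite{Petersen} worked with $L^p$-bounds for $p>n/2$. Our starting point is Czimek's study \cite{Czimek} of $3$-manifolds with $\Ric\in L^2$ and $\Theta\in L^4$, which recalls the general problem of finding the weakest bounds that give compactness. These works use that the curvature norm tends to zero under blow-up. In dimension three they control every point of the manifold, which our theorem does not.

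Under a pointwise lower Ricci bound, volume convergence is due to Colding \cite{Colding}, and rectifiability of limits and spectral convergence to Cheeger and Colding \cite{CC}. This theory was extended to $\Ric_-\in L^p$, $p>n/2$, by Petersen--Wei \cite{PW} and Tian--Zhang \cite{TZ}, and to Kato bounds by Carron--Mondello--Tewodrose \cite{CMT}. At the critical exponent, Lee and Lee \cite{LL} showed that an $L^{n/2}$-bound on the full curvature, with Sobolev, volume growth and diameter bounds, gives limits that are manifolds away from finitely many points. None of these hypotheses deteriorates under blow-up.

Our notion of convergence goes back to B\'erard--Besson--Gallot \cite{BBG} and Kasue--Kumura \cite{KK}. By \cite{KK}, a heat kernel bound alone gives a limiting Dirichlet space. The issue here is to show that this space is Riemannian, has dimension $n$, and has the correct volume. Rectifiable Riemannian limits also occur in the work of Lee--Naber--Neumayer \cite{LNN}, under pointwise scalar curvature bounds and almost Euclidean entropy. As in that work, we do not assert convergence of the distance functions. In K\"ahler geometry, integral Ricci bounds have been used to obtain $\RCD$ structures by Guo and Song \cite{GS}.

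\subsection{The averaged Li--Yau inequality and eigenfunction coordinates}

Let $p_t(x,z)$ be the heat kernel of a closed manifold of volume $V$. The basic estimate of this paper holds with no assumption on the metric:
\begin{equation}\label{LYintro}
\frac1V\int_M\int_M\frac{|\nab_zp_t(x,z)|^2}{p_t(x,z)}\leq\frac n{2t}+(n+2\sqrt n)\Big(\frac1V\int_M\Ric_-^2\Big)^{1/2}.
\end{equation}
The leading term is that of Li and Yau \cite{LY}. For a single base point, the heat kernel may concentrate where the curvature is large. After averaging over the base point it is uniformly distributed, so the curvature enters only through its mean square.

The coordinates are obtained as follows.
\begin{enumerate}
\item The proof of \eqref{LYintro} shows that the averaged entropy of the heat kernel is almost monotone. This is an averaged form of Ni's entropy formula \cite{Ni}. The Sobolev inequality bounds the total change of entropy. Hence at some controlled time $t$, the Hessian of $-\log p_t$ is close to $g/2t$ on average.
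\item It follows that a controlled number of eigenfunctions immerse most of $M$. Suitable linear combinations of them give maps $y:M\to\R^n$ which are almost isometric and which push the heat kernel forward to almost a Gaussian.
\item If $y$ had several sheets, the entropy of the heat kernel would exceed its Euclidean value. The sharp leading term in \eqref{LYintro} excludes this.
\end{enumerate}

\subsection{Overview of the paper}
Section \ref{secprelim} contains notation and a Hessian estimate, and Section \ref{secprecise} the precise results. The entropy estimates are proved in Section \ref{secentropy}. Parts (1), (2) and (3) of Theorem \ref{thmv1} are proved in Sections \ref{seccoord}, \ref{secconv} and \ref{secRCD}. The appendix states the results on $\RCD$ spaces that we quote.

\section{Notations, definitions and prerequisites}\label{secprelim}

\subsection{Basic notation}
Unless stated otherwise, $(M,g)\in\MM(n,\La)$. Constants $C$ depend only on $n$ and $\La$, and further dependence is shown by subscripts. Put $V=\vol(M)$ and $m=V^{-1}\vol$. Taking $u=1$ in \eqref{hypsob} gives $C^{-1}\leq V\leq\La$. Push-forward of measures is denoted by $\#$, and $\omega_n$ is the volume of the unit ball of $\R^n$.

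Let $\mathbf n$ be the outward unit normal and $\Theta(X,Y)=g(\nab_X\mathbf n,Y)$. A smooth function $u$ is a \emph{Neumann function} if $\pr_{\mathbf n}u=0$ on $\pr M$. In that case
\begin{equation}\label{bdry}
\pr_{\mathbf n}|\nab u|^2=-2\Theta(\nab u,\nab u).
\end{equation}

\subsection{The heat kernel}
Let $0=\la_1<\la_2\leq\cdots$ be the Neumann eigenvalues of $-\Delta$, and fix an $L^2$-orthonormal basis of eigenfunctions $\phi_k$. The Neumann heat semigroup $P_t$ has the smooth positive kernel
\[
p_t(x,z)=\sum_ke^{-\la_kt}\phi_k(x)\phi_k(z).
\]
The Sobolev inequality implies \cite[Section 2.4]{Davies}
\begin{equation}\label{ultra}
p_t(x,z)\leq Ct^{-n/2}\qquad(0<t\leq1).
\end{equation}
Using this on the diagonal, first at $t=(1+\la_k)^{-1}$ and then at a general $t\leq1$, we obtain
\begin{equation}\label{eigen}
k+\|\phi_k\|_{L^\infty}^2\leq C(1+\la_k)^{n/2},\qquad
\sum_{\la_k>L}\la_ke^{-2\la_kt}\leq Ct^{-1-n/2}e^{-Lt/2}.
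\end{equation}
Define probability measures on $M$ and $M\times M$ by
\[
d\nu_{x,t}(z)=p_t(x,z)\,d\vol(z),\qquad d\Pi_t(x,z)=d\nu_{x,t}(z)\,dm(x).
\]
The measure $\Pi_t$ is symmetric, so \emph{both of its marginals equal $m$}. By the spectral theorem,
\begin{equation}\label{poincare}
\int|u(x)-u(z)|^2\,d\Pi_t=2\int u\,(u-P_tu)\,dm\leq2t\int|\nab u|^2\,dm.
\end{equation}
We write $\gamma_t(w)=(4\pi t)^{-n/2}e^{-|w|^2/4t}$ for the Gaussian on $\R^n$, and use the same symbol for the corresponding measure.

\subsection{Rectifiable Riemannian spaces}

\begin{definition}
A \emph{rectifiable Riemannian $n$-space} $(X,g,\mu)$ consists of
\begin{itemize}
\item a compact metrizable space $X$ with a finite measure $\mu$ of full support,
\item countably many disjoint compact sets $X_j\subset X$ which cover $X$ up to a null set, and homeomorphisms $\sigma_j:K_j\to X_j$ from compact sets $K_j\subset\R^n$,
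\item a continuous positive definite matrix $(g_{ab})$ on each $K_j$,
\end{itemize}
such that $\mu|_{X_j}=(\sigma_j)_\#(\sqrt{\det g}\,dw)$. A function $u$ on $X$ is \emph{$C^1$ in charts} if each $u\circ\sigma_j$ extends to a $C^1$ function on $\R^n$. Then $|du|_g^2=g^{ab}\pr_au\,\pr_bu$ is defined $\mu$-almost everywhere.
\end{definition}

\subsection{The Hessian estimate}

\begin{lemma}\label{lemhess}
If $u$ is a Neumann function with $\|u\|_{L^\infty}+\|\Delta u\|_{L^2}\leq1$, then
\[
\|\nab^2u\|_{L^2(M)}+\|\nab u\|_{L^4(M)}+\|\nab u\|_{L^3(\pr M)}\leq C.
\]
\end{lemma}

\begin{proof}
Let $J=\|\nab^2u\|_{L^2}$. We have
\[
\int_M|\nab u|^4=-\int_Mu\,\mathrm{div}(|\nab u|^2\nab u)\leq(2+\sqrt n)\int_M|\nab u|^2|\nab^2u|,
\]
so $\|\nab u\|_{L^4}^2\leq CJ$. The trace inequality applied to $|\nab u|^3$ gives $\int_{\pr M}|\nab u|^3\leq C(J^2+J^{3/2})$. By Bochner's formula, \eqref{bdry} and H\"older's inequality,
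\[
J^2=\int_M\big((\Delta u)^2-\Ric(\nab u,\nab u)\big)-\int_{\pr M}\Theta(\nab u,\nab u)\leq C(1+J+J^{4/3}).
\]
Hence $J\leq C$.
\end{proof}

\begin{corollary}\label{corgram}
Let $F=(\phi_1,\dots,\phi_N)$ with $\la_N\leq L$, and let $G_{kl}=g(\nab\phi_k,\nab\phi_l)$ for $k,l\leq N$. Then
\[
N+\|\Delta F\|_{L^\infty}+\|\nab^2F\|_{L^2}+\|G\|_{L^2}+\|\nab G\|_{L^1}\leq C_L.
\]
Moreover $G=a\widetilde G$, where the function $a$ and the matrix $\widetilde G$ have $H^1$-norms at most $C_L$, and
\begin{equation}\label{gramosc}
\int|G(x)-G(z)|\,d\Pi_t\leq C_L\sqrt t.
\end{equation}
\end{corollary}

\begin{proof}
The first claim follows from \eqref{eigen}, Lemma \ref{lemhess} and $|\nab G|\leq2|\nab F||\nab^2F|$. Put $a=(1+|\nab F|^2)^{1/2}$ and $\widetilde G=G/a$. Then $|\widetilde G|\leq a$ and $|\nab a|+|\nab\widetilde G|\leq C|\nab^2F|$. For \eqref{gramosc}, apply \eqref{poincare} to both factors and use the Cauchy--Schwarz inequality.
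\end{proof}

\section{The precise version of the main results}\label{secprecise}

\begin{theorem}[Regular coordinates, version 2]\label{thmcoord}
For $\ep\in(0,1)$ there are $r_0>0$ and $N\in\mathbb N$, depending only on $n,\La,\ep$, with the following property. Let $(M,g)\in\MM(n,\La)$, $0<s\leq r_0^2$ and $F=(\phi_1,\dots,\phi_N)$. There is a Borel set $M_s\subset M$ with $\vol(M\setminus M_s)\leq\ep$ such that for each $x\in M_s$ there are an $n\times N$ matrix $A_x$ with $|A_x|\leq C_\ep$ and an open set $U\subset M\setminus\pr M$ for which
\[
y=A_x(F-F(x)):M\to\R^n,\qquad B^{ab}=g(\nab y^a,\nab y^b)
\]
satisfy:
\begin{enumerate}
\item $y$ maps $U$ diffeomorphically onto its image, and $|B-\Id|\leq\ep$ on $U$;
\item $\nu_{x,s}(U)\geq1-\ep$ and $\gamma_s(y(U))\geq1-\ep$;
\item $|p_s(x,z)/\gamma_s(y(z))-1|\leq\ep$ for $z\in U$;
\item $\int_M\big(|B-\Id|+s|\nab^2y|^2\big)\,d\nu_{x,s}\leq\ep$.
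\end{enumerate}
\end{theorem}

In the coordinates $y$, the inverse metric is $B$ and the Christoffel symbols are the components of $-\nab^2y$. Part (1) of Theorem \ref{thmv1} follows by decreasing $\ep$, taking $r=r_0$, $s=r^2$, and restricting to $|y|<r$.

\begin{corollary}[Uniform Weyl law]\label{corweyl}
Uniformly over $\MM(n,\La)$,
\[
\lim_{t\to0}\int_M\big|(4\pi t)^{n/2}p_t(x,x)-1\big|\,d\vol(x)=0,\qquad
\lim_{k\to\infty}\la_k\Big(\frac{\omega_nV}k\Big)^{2/n}=4\pi^2.
\]
\end{corollary}

\begin{theorem}[Compactness, version 2]\label{thmconv}
Let $(M_i,g_i)\in\MM(n,\La)$ have eigenvalues $\la_{i,k}$ and eigenfunctions $\phi_{i,k}$. After passing to a subsequence, there are a rectifiable Riemannian $n$-space $(X,g,\mu)$ and an orthonormal basis $(\phi_k)$ of $L^2(\mu)$ as follows. The $\phi_k$ are continuous, separate points, and are $C^1$ in charts.
\begin{enumerate}
\item {\bf Metrics.} For each $j$ and all large $i$ there is a smooth embedding $\sigma_{i,j}$ of a neighbourhood of $K_j$ into $M_i$, and $\sigma_{i,j}^*g_i\to g$ uniformly on $K_j$. For fixed $j\neq j'$, the images of $K_j$ and $K_{j'}$ are disjoint for large $i$.
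\item {\bf Volumes.} $\vol(M_i)\to\mu(X)=\sum_j\int_{K_j}\sqrt{\det g}\,dw$.
\item {\bf Spectra.} $\la_{i,k}\to\la_k<\infty$, and $\phi_{i,k}\circ\sigma_{i,j}\to\phi_k\circ\sigma_j$ uniformly on $K_j$ together with first derivatives. The energy $\int_X|du|^2_g\,d\mu$, defined on smooth functions of finitely many $\phi_k$, is closable. Its closure $\EE$ is a strongly local Dirichlet form with eigenvalues $\la_k$ and eigenfunctions $\phi_k$.
\end{enumerate}
\end{theorem}

Let $\Gamma(u)$ be the extension of $|du|_g^2$ to the domain $D(\EE)$. The \emph{intrinsic distance} of $X$ is
\begin{equation}\label{dist}
d(x,z)=\sup\{u(x)-u(z):u\in D(\EE)\cap C(X),\ \Gamma(u)\leq1\}.
\end{equation}

\begin{theorem}[Higher regularity of the limit]\label{thmRCD}
In Theorem \ref{thmconv}, assume also that $\inf_i\la_{i,2}>0$ and that, for some $K\in\R$,
\[
\int_{M_i}(\Ric-Kg_i)_-^2+\int_{\pr M_i}\Theta_-^3\to0.
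\]
Then $d$ is a distance inducing the topology of $X$, the space $(X,d,\mu)$ is $\RCD(K,n)$, and $\mu$ is its Hausdorff measure $\HH^n$.
\end{theorem}

For example, if $K=n-1$, the Bishop--Gromov inequality on $X$ gives $\lim\vol(M_i)\leq\vol(\mathbb S^n)$. Thus Bishop's inequality is stable under $L^2$ errors in this class, in every dimension.

\begin{remark}\label{remexamples}
Let $n\geq5$. Shrinking a region by a factor $\ell$ multiplies its integral of $|\Ric|^2$ by $\ell^{n-4}$, so small necks cost almost nothing. Two examples, not used below, explain the form of our results.
\begin{itemize}
\item Take the connected sum of a flat torus with many tiny copies of a fixed non-orientable manifold. This stays in a fixed class $\MM(n,\La)$: the Sobolev inequalities of the pieces are patched with logarithmic cut-offs, whose gradients are small in $L^n$. The summands can be arbitrarily dense. So the topology is not controlled, and almost Euclidean charts of uniform size must have holes.
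\item Join $k^n$ flat tori of side $1/k$ by tiny necks, in the pattern of a cubic lattice. The volume and $\int|\Ric|^2$ are bounded, and balls of radius $r\leq1$ have volume at least $c_nr^n$. Yet the first $k^n$ eigenvalues are as small as we like. So a volume radius bound cannot replace \eqref{hypsob}.
\end{itemize}
We do not know whether the exponent $2$ in \eqref{hypcurv} can be lowered.
\end{remark}

\section{The averaged entropy of the heat kernel}\label{secentropy}

Write $p=p_t(x,z)=e^{-f}$, and let all derivatives act on $z$. Define
\begin{gather*}
H(t)=\int f\,d\Pi_t,\qquad I(t)=\int|\nab f|^2\,d\Pi_t=\int\Delta f\,d\Pi_t,\\
J(t)^2=\int|\nab^2f|^2\,d\Pi_t,\qquad Q(t)=\int\Big|t\nab^2f-\frac g2\Big|^2d\Pi_t=t^2J^2-tI+\frac n4.
\end{gather*}
Then $H'=I$, $I\leq\sqrt n\,J$ and $tJ\leq\sqrt Q+\sqrt n/2$.

\begin{proposition}\label{propentropy}
For $0<t\leq1$,
\begin{equation}\label{entropy}
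tI(t)\leq\frac n2+Ct^{2/3},\qquad H(t)\leq\frac n2\log(4\pi et)+Ct^{2/3}.
\end{equation}
Moreover,
\begin{equation}\label{Qint}
\int_0^{1/2}Q(t)\,\frac{dt}t\leq C.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Control of the curvature terms.} Since $f$ is a Neumann function of $z$,
\[
\int|\nab f|^4\,d\Pi_t=\int\mathrm{div}(|\nab f|^2\nab f)\,d\Pi_t\leq(2+\sqrt n)\int|\nab f|^2|\nab^2f|\,d\Pi_t.
\]
This gives the following inequality, which is familiar from parabolic equations (see for instance \cite{Winkler}):
\begin{equation}\label{GN}
\Big(\int|\nab f|^4\,d\Pi_t\Big)^{1/2}\leq(2+\sqrt n)J.
\end{equation}
Because the $z$-marginal of $\Pi_t$ is $m$, we deduce
\begin{equation}\label{ricterm}
\int\Ric_-(z)\,|\nab f|^2\,d\Pi_t\leq(2+\sqrt n)\|\Ric_-\|_{L^2(m)}J.
\end{equation}
Next apply the trace inequality to $p|\nab f|^3$ and average over $x$. By \eqref{GN},
\begin{align*}
\int_M\int_{\pr M}p|\nab f|^3\,dm(x)&\leq C\int\big(|\nab f|^4+|\nab f|^2|\nab^2f|+|\nab f|^3\big)\,d\Pi_t\\
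&\leq C(J^2+J^{3/2}).
\end{align*}
We also have $\int_M\int_{\pr M}p\,\Theta_-^3\,dm(x)=V^{-1}\int_{\pr M}\Theta_-^3\leq C$. By H\"older's inequality,
\begin{equation}\label{thetaterm}
\int_M\int_{\pr M}p\,\Theta_-|\nab f|^2\,dm(x)\leq C(J+J^{4/3}).
\end{equation}

{\bf The differential inequality.} Bochner's formula gives
\[
(\pr_t-\Delta)(p|\nab f|^2)=-2p\big(|\nab^2f|^2+\Ric(\nab f,\nab f)\big).
\]
Integrating, and using \eqref{bdry}, \eqref{ricterm} and \eqref{thetaterm}, we get
\begin{equation}\label{Iprime}
I'\leq-2J^2+C(J+J^{4/3}).
\end{equation}
In particular $I'\leq-I^2/n+C$, and hence $I\leq n/t+C$. So $D=\frac n2-tI$ is bounded on $(0,1]$. By \eqref{Iprime} and Young's inequality,
\[
(tD)'\geq2Q-Ct^2(J+J^{4/3})\geq2Q-Ct^{2/3}(1+Q^{2/3})\geq Q-Ct^{2/3}.
\]
Integration from $0$ yields
\begin{equation}\label{Dlower}
D(t)\geq\frac1t\int_0^tQ-Ct^{2/3},
\end{equation}
which contains the first estimate in \eqref{entropy}.

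{\bf Control of the entropy.} Let $S=\frac n2\log(4\pi et)-H$, so that $S'=D/t$. We claim that $\liminf_{t\to0}S(t)\geq0$. Choose a smooth isometric embedding $\iota$ of $M$ into a Euclidean space, and put $q_x(z)=(4\pi t)^{-n/2}e^{-|\iota(z)-\iota(x)|^2/4t}$. Since $\iota(M)$ is a compact smooth $n$-dimensional submanifold with boundary, $\sup_x\int_Mq_x\leq1+o(1)$ as $t\to0$. Jensen's inequality gives $\int\log(q_x/p)\,d\nu_{x,t}\leq\log\int_Mq_x$. Together with \eqref{poincare} and $|\nab\iota|^2=n$, this shows
\[
H(t)\leq\frac n2\log(4\pi t)+\frac1{4t}\int|\iota(z)-\iota(x)|^2\,d\Pi_t+o(1)\leq\frac n2\log(4\pi et)+o(1),
\]
as claimed. No uniformity in $M$ is needed for the claim. Now \eqref{Dlower} gives
\[
S(t)\geq\int_0^t\frac1{\tau^2}\int_0^\tau Q(s)\,ds\,d\tau-Ct^{2/3}=\int_0^tQ(s)\Big(\frac1s-\frac1t\Big)ds-Ct^{2/3}.
\]
The second estimate in \eqref{entropy} follows. Finally, $S(1)\leq C$ by \eqref{ultra}, which proves \eqref{Qint}.
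\end{proof}

\begin{remark}
On an arbitrary closed manifold put $\kappa=(n+2\sqrt n)\|\Ric_-\|_{L^2(m)}$. By \eqref{ricterm}, $I'\leq-2J(J-\kappa/\sqrt n)$. Hence $I'\leq-\frac2n(I-\kappa)^2$ whenever $I>\kappa$. This proves \eqref{LYintro}.
\end{remark}

\section{Existence of regular coordinates}\label{seccoord}

We prove Theorem \ref{thmcoord} in three steps.
\begin{itemize}
\item Section \ref{secrank}. Finitely many eigenfunctions immerse most of $M$.
\item Section \ref{secsheets}. The entropy controls the number of sheets of an almost isometric map.
\item Section \ref{secconclusion}. Construction of the coordinates.
\end{itemize}

\subsection{Nondegeneracy of the eigenfunction map}\label{secrank}

\begin{proposition}\label{proprank}
For $\alpha\in(0,1)$ there are $L=L(n,\La,\alpha)$ and a Borel set $E\subset M$ with $m(E)\geq1-\alpha$ such that
\[
\sum_{\la_k\leq L}d\phi_k\otimes d\phi_k\geq C^{-1}\alpha\,g\quad\text{on }E.
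\]
\end{proposition}

\begin{proof}
By \eqref{Qint} there is $t\in[C_\alpha^{-1},1/2]$ with $Q(t)\leq\alpha/48$. For fixed $z$, let $\mathbb E_z$ denote integration in $x$ against the probability measure $p_t(x,z)\,d\vol(x)$. Differentiating $\int p_t(x,z)\,d\vol(x)=1$ twice in $z$ gives
\[
\mathbb E_z[df\otimes df]=\mathbb E_z[\nab^2f].
\]
Hence, by Jensen's inequality and \eqref{GN},
\[
\int\Big|t\,\mathbb E_z[df\otimes df]-\frac g2\Big|^2dm(z)\leq\frac\alpha{48},\qquad
\int t^2\,\mathbb E_z|\nab f|^4\,dm(z)\leq C.
\]
Thus for $z$ outside a set of $m$-measure $2\alpha/3$, and every unit vector $\xi\in T_zM$, the function $Y=\sqrt t\,df(\xi)$ of $x$ satisfies $\mathbb E_zY^2\geq1/4$ and $\mathbb E_zY^4\leq C/\alpha$. By H\"older's inequality,
\[
\int_M|d_zp_t(x,z)(\xi)|\,d\vol(x)\geq\mathbb E_z|Y|\geq(\mathbb E_zY^2)^{3/2}(\mathbb E_zY^4)^{-1/2}\geq C^{-1}\sqrt\alpha.
\]
The Cauchy--Schwarz inequality and Parseval's identity now give
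\[
\sum_ke^{-2\la_kt}\,d\phi_k(\xi)^2\geq c\,\alpha,\qquad c=c(n,\La)>0.
\]
By \eqref{eigen} we can choose $L=L(n,\La,\alpha)$ so that $\sum_{\la_k>L}e^{-2\la_kt}|\nab\phi_k|^2$ has mean at most $c\alpha^2/6$. This sum is then at most $c\alpha/2$ outside a further set of measure $\alpha/3$.
\end{proof}

\subsection{Entropy and the number of sheets}\label{secsheets}

The next lemma involves no curvature assumption. The function $q$ in it is the share that a point has in the mass of its fibre.

\begin{lemma}\label{lemsheets}
For $K\geq1$ and $\alpha\in(0,1)$ there is $\beta=\beta(n,K,\alpha)\in(0,\alpha)$ with the following property. Let $M$ be any compact Riemannian $n$-manifold, and let $\nu=p\,\vol$ be a probability measure with smooth density $p=e^{-f}$. Let $y:M\to\R^n$ have Neumann components, and put $B^{ab}=g(\nab y^a,\nab y^b)$. Assume
\begin{gather*}
p\leq K,\qquad\int|\nab f|^2\,d\nu\leq K,\qquad\int\big(|B-\Id|+|\nab^2y|^2\big)\,d\nu\leq\beta,\\
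\Big|\int e^{\mathrm i\xi\cdot y}\,d\nu-e^{-|\xi|^2}\Big|\leq\beta(1+|\xi|^2)\quad\text{for all }\xi\in\R^n.
\end{gather*}
Then there are a Borel set $W\subset M$ and a Borel function $q:W\to(0,1]$ such that
\begin{itemize}
\item[(a)] $\nu(W)\geq1-\alpha$, and $|B-\Id|+\big|p/(q\,\gamma_1(y))-1\big|\leq\alpha$ on $W$;
\item[(b)] the sum of $q$ over each nonempty fibre of $y|_W$ is $1$;
\item[(c)] $\int_W(1-q)\,d\nu\leq\int_Mf\,d\nu-\frac n2\log(4\pi e)+\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a sequence of such data with $\beta\to0$, and omit its index. It suffices to construct $W$ and $q$ satisfying (a)--(c) with $o(1)$ in place of $\alpha$. By L\'evy's theorem, $y_\#\nu\to\gamma_1$ weakly. We first improve this to convergence in total variation.

Let $\eta=\eta_0(B)$, where $\eta_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ near $\Id$ and supported in $\{|B-\Id|\leq1/2\}$. The map $y$ is a local diffeomorphism near the support of $\eta$. This support avoids $\pr M$, because $B$ is singular there. So $y_\#(\eta\nu)$ has a density $\rho_\eta$. The vector fields $X_a=\sum_b(B^{-1})_{ab}\nab y^b$ satisfy $X_ay^b=\delta_a^b$. For $\zeta\in C_c^1(\R^n)$ with $|\zeta|\leq1$ we therefore have
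\[
\int\rho_\eta\,\pr_a\zeta\,dw=-\int_M\zeta(y)\,\mathrm{div}(\eta pX_a)\leq C_n\int\big(|\nab f|+|\nab^2y|\big)\,d\nu\leq C_n\sqrt K.
\]
Thus $\rho_\eta$ is bounded in $BV(\R^n)$. Since $\nu(\eta\neq1)\to0$, it converges weakly to $\gamma_1$. By compactness in $BV$ it converges in $L^1_{loc}$, and then in $L^1$ because its mass is at most $1$.

Choose $\delta\to0$ so slowly that $W_0=\{|B-\Id|<\delta\}$ has $\nu(W_0)\to1$. By the area formula, $y_\#(\nu|_{W_0})$ has density
\[
\rho(w)=\sum_{z\in W_0,\ y(z)=w}\frac{p(z)}{\sqrt{\det B(z)}},
\]
and $\rho\to\gamma_1$ in $L^1$. Choose $\delta'\to0$ so slowly that $\Omega=\{|\rho/\gamma_1-1|<\delta'\}$ has $\gamma_1(\Omega)\to1$. Put
\[
W=W_0\cap y^{-1}(\Omega),\qquad q=\frac p{\rho(y)\sqrt{\det B}}.
\]
Then (a) and (b) hold. On $W$ we have $f=-\log q-\log\gamma_1(y)+o(1)$ uniformly, and outside $W$ we have $f\geq-\log K$. Moreover,
\[
-\int_W\log\gamma_1(y)\,d\nu=-\int_\Omega\rho\log\gamma_1\,dw\longrightarrow-\int_{\R^n}\gamma_1\log\gamma_1\,dw=\frac n2\log(4\pi e).
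\]
Since $-\log q\geq1-q$, this proves (c).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmcoord}}\label{secconclusion}

Let $\alpha>0$ be small; it will be fixed in terms of $n,\La,\ep$. Take $L$ and $E$ from Proposition \ref{proprank}. In this proof $F$ consists of the eigenfunctions with $\la_k\leq L$. Their number is at most $C_\alpha$, so adding zero columns to $A_x$ gives the form stated in the theorem.

For $x\in E$ choose $A_x$ with $|A_x|\leq C_\alpha$ such that $A_x\circ dF_x:T_xM\to\R^n$ is an isometry. Then $y=A_x(F-F(x))$ satisfies
\[
y(x)=0,\qquad|\Delta y|\leq C_\alpha,\qquad|B(z)-\Id|\leq C_\alpha|G(z)-G(x)|.
\]

{\bf Choice of good points.} For $s\leq1$ put
\begin{align*}
b(x,\tau)&=\int|G(z)-G(x)|\,d\nu_{x,\tau}(z),\\
e(x)&=b(x,s)+\frac1s\int_0^sb(x,\tau)\,d\tau+s\int|\nab^2F|^2\,d\nu_{x,s}.
\end{align*}
By Corollary \ref{corgram}, $\int e\,dm\leq C_\alpha\sqrt s$. Write $f=-\log p_s(x,\cdot)$, and suppose $s^{1/4}\leq\alpha$. By \eqref{entropy} and Markov's inequality there is $E'\subset E$ with $m(E')\geq1-3\alpha$ on which
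\[
e(x)\leq C_\alpha s^{1/4},\qquad s\int|\nab f|^2\,d\nu_{x,s}\leq C/\alpha.
\]

{\bf The distribution of $y$.} Fix $x\in E'$ and $\xi\in\R^n$. Put $\chi(\tau)=\int e^{\mathrm i\xi\cdot y/\sqrt s}\,d\nu_{x,\tau}$, so that $\chi(0)=1$. The integrand is a Neumann function, and therefore
\[
\chi'(\tau)=\int\Big(\frac{\mathrm i\,\xi\cdot\Delta y}{\sqrt s}-\frac{\xi^TB\xi}s\Big)e^{\mathrm i\xi\cdot y/\sqrt s}\,d\nu_{x,\tau}.
\]
Hence $|\chi'+s^{-1}|\xi|^2\chi|\leq C_\alpha\big(s^{-1/2}|\xi|+s^{-1}|\xi|^2b(x,\tau)\big)$. Integrating over $[0,s]$ gives
\[
|\chi(s)-e^{-|\xi|^2}|\leq C_\alpha s^{1/4}(1+|\xi|^2).
\]
Consequently, if $s\leq r_0^2$ with $r_0=r_0(n,\La,\alpha)$ small, Lemma \ref{lemsheets} applies with $K=C/\alpha$ to the metric $g/s$, the measure $\nu_{x,s}$ and the map $y/\sqrt s$. Its third hypothesis gives assertion (4). We obtain $W$ and $q$ with
\begin{equation}\label{sheetbound}
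\int_W(1-q)\,d\nu_{x,s}\leq h(x)+\alpha,\qquad h(x):=\int f\,d\nu_{x,s}-\frac n2\log(4\pi es).
\end{equation}

{\bf Injectivity.} By \eqref{ultra}, $h\geq-C$ on all of $M$, with $C$ independent of $\alpha$. By \eqref{entropy}, $\int h\,dm\leq Cs^{2/3}\leq C\alpha$. Therefore
\[
\int_{E'}(h+\alpha)\,dm\leq C\alpha.
\]
The integrand is nonnegative by \eqref{sheetbound}. So the set $M_s=\{x\in E':h(x)+\alpha\leq\alpha^{2/3}\}$ has $m(M_s)\geq1-C\alpha^{1/3}$.

Let $x\in M_s$. By \eqref{sheetbound}, the set $\{z\in W:q(z)>1-\alpha^{1/3}\}$ contains a compact set $W'$ with $\nu_{x,s}(W')\geq1-C\alpha^{1/3}$. Since $q>1/2$ on $W'$, part (b) of Lemma \ref{lemsheets} shows that $y$ is injective on $W'$. By part (a),
\[
|B-\Id|+|p_s(x,\cdot)/\gamma_s(y)-1|<C\alpha^{1/3}\quad\text{on }W'.
\]
A local diffeomorphism that is injective on a compact set is injective near it. So both properties persist on an open neighbourhood $U$ of $W'$. A change of variables gives $\gamma_s(y(U))\geq1-C\alpha^{1/3}$. Taking $\alpha=C^{-1}\ep^3$ completes the proof. \qed

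\begin{proof}[Proof of Corollary \ref{corweyl}]
Let $x\in M_s$. By Theorem \ref{thmcoord} and \eqref{ultra},
\begin{align*}
p_{2s}(x,x)=\int p_s(x,\cdot)\,d\nu_{x,s}&=\int_{y(U)}\gamma_s^2\,dw+O(\ep s^{-n/2})\\
&=(8\pi s)^{-n/2}+O(\ep s^{-n/2}).
\end{align*}
On $M\setminus M_s$ we use \eqref{ultra}. This proves the first limit. For the second, take any $M_i\in\MM(n,\La)$ and $L_i\to\infty$. By the first limit, the Laplace transforms of the measures $\vol(M_i)^{-1}L_i^{-n/2}\sum_k\delta_{\la_{i,k}/L_i}$ converge to $(4\pi t)^{-n/2}$. By the continuity theorem for Laplace transforms, the masses they give to $[0,1]$ converge to $\omega_n/(2\pi)^n$. This is the asserted law, written for the counting function.
\end{proof}

\section{Convergence of Riemannian manifolds with boundary}\label{secconv}

We now prove Theorem \ref{thmconv}. We pass to subsequences without changing notation, and write $\vol_i$ for the volume measure of $M_i$.

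\subsection{The limit space and its energy}
By \eqref{eigen} and Corollary \ref{corweyl}, $1+\la_{i,k}$ is comparable to $k^{2/n}$ and $|\phi_{i,k}|\leq C\sqrt k$. Hence $\Phi_i=(\phi_{i,k})_{k\geq1}$ maps $M_i$ into the compact metrizable space $Z=\prod_k[-C\sqrt k,C\sqrt k]$. We may assume that $\la_{i,k}\to\la_k$ for all $k$, and that $(\Phi_i)_\#\vol_i\to\mu$ weakly.

Let $X$ be the support of $\mu$, and let $\phi_k$ be the coordinate functions of $Z$. They are orthonormal in $L^2(\mu)$, and $\vol(M_i)\to\mu(X)$. For fixed $t>0$, the series $\sum_ke^{-\la_{i,k}t}\phi_k(x)\phi_k(z)$ converges uniformly on $Z\times Z$, as $i\to\infty$, to the continuous function
\[
p_t(x,z)=\sum_ke^{-\la_kt}\phi_k(x)\phi_k(z).
\]
So $p_t$ is symmetric and nonnegative on $X\times X$, and $\int p_t(x,z)\,d\mu(z)=1$ for $x\in X$.

Let $u_i$ be bounded in $H^1(M_i)$. Along a subsequence, its coefficients in the basis $(\phi_{i,k})$ converge to numbers $c_k$. Put $u^{(N)}=\sum_{k\leq N}c_k\phi_k$, and let $u$ be the limit of $u^{(N)}$ in $L^2(\mu)$. The uniform growth of the eigenvalues gives
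\begin{equation}\label{rellich}
\lim_{N\to\infty}\limsup_{i\to\infty}\|u_i-u^{(N)}\circ\Phi_i\|_{L^2(M_i)}=0.
\end{equation}
In particular $(\Phi_i,u_i)_\#\vol_i\to(\mathrm{id},u)_\#\mu$, and the same holds jointly for countably many such sequences. Apply this to the factors $a$ and $\widetilde G$ of Corollary \ref{corgram}, for every $N$. Let $G_i$ denote the infinite matrix $(g_i(\nab\phi_{i,k},\nab\phi_{i,l}))_{k,l}$. We obtain a Borel matrix function $G$ on $X$ such that
\begin{equation}\label{joint}
(\Phi_i,G_i)_\#\vol_i\to(\mathrm{id},G)_\#\mu\quad\text{weakly}.
\end{equation}
Each entry of $G_i$ is bounded in $L^2$. So \eqref{joint} may also be tested against continuous functions of linear growth in finitely many entries.

Let $\psi$ be a smooth function of finitely many $\phi_k$, and let $u_i=\psi\circ\Phi_i$. By \eqref{rellich}, $\psi$ lies in the closed span of the $\phi_k$. Such functions are dense, so $(\phi_k)$ is a basis of $L^2(\mu)$. By the chain rule, $\Delta u_i$ is bounded in $L^2$. Hence the tails of the eigenfunction expansion of $\int|\nab u_i|^2$ are uniformly small, and in the limit
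\begin{equation}\label{energy}
\EE(\psi):=\sum_k\la_k\langle\psi,\phi_k\rangle^2=\int_X\sum_{k,l}\pr_k\psi\,\pr_l\psi\,G_{kl}\,d\mu.
\end{equation}
The series defines a closed form, for which these functions $\psi$ are a core. It is a Dirichlet form because its semigroup has the Markov kernel $p_t$. It is strongly local because the integrand in \eqref{energy} obeys the Leibniz rule.

\subsection{Construction of charts on the limit}
For $\ep\in\{1/10,1/11,\dots\}$ apply Theorem \ref{thmcoord} with $s=r_0^2$. We may assume that, for each such $\ep$, the closures of the sets $\{(\Phi_i(x),A_x):x\in(M_i)_s\}$ converge in the Hausdorff sense. Let $Y_\ep\subset Z$ be the projection of the limit. Then $\mu(X\setminus Y_\ep)\leq\ep$.

Fix $x\in X\cap Y_\ep$. Choose $x_i\in(M_i)_s$ with $\Phi_i(x_i)\to x$ and $A_{x_i}\to A$. Let $y_i,B_i,U_i$ be given by Theorem \ref{thmcoord}, and let $p_i$ be the heat kernel of $M_i$ based at $x_i$ at time $s$. On $X$ put
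\[
y=A(F-F(x)),\qquad B=AGA^T,\qquad p=p_s(x,\cdot).
\]
The convergence \eqref{joint} holds jointly with $(y_i,B_i,p_i)$ and $(y,B,p)$.

Choose $R$ with $\gamma_s(\{|w|>R\})\leq\ep$. Let $\theta_0(w,B,p)$ be a smooth function with values in $[0,1]$ which equals $1$ on
\[
\{|w|\leq R,\ |B-\Id|\leq\ep,\ |p/\gamma_s(w)-1|\leq\ep\}
\]
and is supported in the analogous set with $2R$ and $2\ep$. Put $\theta_i=\theta_0(y_i,B_i,p_i)$ and $\theta=\theta_0(y,B,p)$. We have
\begin{equation}\label{gradtheta}
|\nab\theta_i|\leq C\,|d\theta_0|(y_i,B_i,p_i)\,\big(1+|\nab^2y_i|+|\nab p_i|\big),
\end{equation}
and the last factor is bounded in $L^2(M_i)$ independently of $i$.

{\bf Sums over fibres.} For $u\in C^\infty(M_i)$ define
\[
T_iu(w)=\sum_{y_i(z)=w}\theta_i(z)u(z).
\]
The support of $\theta_i$ avoids $\pr M_i$, and $y_i$ is a local diffeomorphism near it. So $T_iu$ is smooth and supported in $\{|w|\leq2R\}$. It is the density of $(y_i)_\#(\theta_iu\sqrt{\det B_i}\,\vol_i)$, and
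\[
\|\nab T_iu\|_{L^1}\leq C\int_{M_i}|\nab(\theta_iu)|.
\]
Let $u$ be a polynomial with rational coefficients in $\theta$, the $\phi_k$ and the $\arctan G_{kl}$, and let $u_i$ be the corresponding function on $M_i$. By \eqref{gradtheta} and Corollary \ref{corgram}, $T_iu_i$ is bounded in $W^{1,1}(\R^n)$. By \eqref{joint} and Rellich's theorem, it converges in $L^1$ to a function $Tu$, which is the density of $y_\#(\theta u\sqrt{\det B}\,\mu)$.

\begin{lemma}\label{lemchart}
The set $K=\{w:T1(w)=T\theta(w)=1\}$ satisfies $\gamma_s(K)\geq1-C\ep$. After removing a null set from $K$, there is a Borel map $\sigma:K\to X$ with $y\circ\sigma=\mathrm{id}$ such that, with $g=B^{-1}\circ\sigma$:
\begin{itemize}
\item[(a)] $\mu|_{\sigma(K)}=\sigma_\#(\sqrt{\det g}\,dw)$ and $\int_{\sigma(K)}p\,d\mu\geq1-C\ep$.
\item[(b)] Each $\phi_k\circ\sigma$ is the restriction of a function in $W^{1,1}(\R^n)$. Their differentials $v_k$ satisfy $G_{kl}\circ\sigma=g^{ab}(v_k)_a(v_l)_b$ on $K$.
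\item[(c)] There are smooth embeddings $\sigma_i$ of open sets $O_i\subset\R^n$ into $M_i$ with the following property. Every subsequence has a further subsequence along which almost every $w\in K$ lies in $O_i$ for large $i$, and at $w$
\[
\sigma_i^*g_i\to g,\qquad\Phi_i\circ\sigma_i\to\sigma,\qquad d(\phi_{i,k}\circ\sigma_i)\to v_k.
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\bf The size of $K$.} Let $N_i(w)$ be the number of points of $y_i^{-1}(w)$ at which $\theta_i>0$. By the area formula,
\[
\int N_i\,d\gamma_s=\int_{\{\theta_i>0\}}\gamma_s(y_i)\sqrt{\det B_i}\,d\vol_i\leq(1+C\ep)\int p_i\,d\vol_i=1+C\ep.
\]
Over each $w\in y_i(U_i)$ with $|w|\leq R$ lies a point with $\theta_i=1$, and these $w$ have $\gamma_s$-measure at least $1-2\ep$. So on a set of $\gamma_s$-measure at least $1-C\ep$, that point is the only one counted by $N_i$. There $T_i1=T_i\theta_i=1$. Convergence in $L^1$ gives $\gamma_s(K)\geq1-C\ep$.

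{\bf The map $\sigma$.} Let $O_i$ be the open set of $w$ such that $T_i1(w)<4/3$ and some point over $w$ has $\theta_i>2/3$. That point is unique; call it $\sigma_i(w)$. It is a smooth right inverse of $y_i$, so $\sigma_i$ is an embedding and $\sigma_i^*g_i=B_i^{-1}\circ\sigma_i$.

Pass to a subsequence along which $T_iu_i\to Tu$ almost everywhere for all our polynomials $u$. For almost every $w\in K$, the sums of $\theta_i$ and of $\theta_i^2$ over the fibre both tend to $1$. So one term tends to $1$ and the sum of the others tends to $0$. Hence $w\in O_i$ for large $i$, and
\[
u_i(\sigma_i(w))\to Tu(w).
\]
In particular $T(u^2)=(Tu)^2$ almost everywhere on $K$.

Disintegrate $\theta\sqrt{\det B}\,\mu=\int\mu_w\,dw$ along $y$, so that $\int u\,d\mu_w=Tu(w)$. For almost every $w\in K$, the measure $\mu_w$ is a probability measure under which every $u$ has variance zero. The $\phi_k$ separate points, so $\mu_w$ is the Dirac mass at $\sigma(w):=(T\phi_k(w))_k$. It follows that $u(\sigma(w))=Tu(w)$. Thus $\theta(\sigma(w))=1$, which gives (a), and
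\begin{equation}\label{pointwise}
\Phi_i(\sigma_i(w))\to\sigma(w),\qquad G_i(\sigma_i(w))\to G(\sigma(w)).
\end{equation}

{\bf Derivatives.} Where $B$ is invertible, let $\hat v_k$ be the $k$-th column of $B^{-1}AG$, and define $\hat v_{i,k}$ on $M_i$ in the same way. The components of $\hat v_{i,k}$ are the partial derivatives of $\phi_{i,k}$ in the local coordinates $y_i$. By \eqref{pointwise}, assertion (c) and the identity in (b) hold with $v_k=\hat v_k\circ\sigma$. It remains to prove that $T\phi_k\in W^{1,1}$, with differential $v_k$ almost everywhere on $K$.

Differentiating the sum over the fibre gives
\[
\pr_aT_i\phi_{i,k}\,dw=(y_i)_\#\Big(\Big(\theta_i(\hat v_{i,k})_a+\phi_{i,k}\frac{\pr\theta_i}{\pr y_i^a}\Big)\sqrt{\det B_i}\,\vol_i\Big).
\]
By \eqref{joint}, the first term converges weakly to $y_\#(\theta(\hat v_k)_a\sqrt{\det B}\,\mu)$. This measure is absolutely continuous, with density $(v_k)_a$ on $K$. By \eqref{gradtheta}, the weak limit $\varpi$ of the second term satisfies
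\[
\Big|\int\zeta\,d\varpi\Big|^2\leq C_{\ep,k}\int_X\zeta(y)^2\,|d\theta_0|^2(y,B,p)\,d\mu\qquad(\zeta\in C_c(\R^n)).
\]
Now $d\theta_0=0$ wherever $\theta_0\in\{0,1\}$. So $\varpi$ is absolutely continuous with respect to
\[
y_\#\big(\theta(1-\theta)\sqrt{\det B}\,\mu\big)=(T1-T\theta)\,dw,
\]
and this measure vanishes on $K$. This proves (b).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmconv}}
Among the sets $\sigma(K)$, for all $\ep$ and $x$, choose countably many whose union has maximal measure. Let $X'$ be the complement of that union. It meets every $\sigma(K)$ in a null set. By Lemma \ref{lemchart}(a), $\int_{X'}p_s(x,\cdot)\,d\mu\leq C\ep$ for $x\in X\cap Y_\ep$. By symmetry of the heat kernel,
\[
\mu(X')=\int_X\int_{X'}p_s(x,z)\,d\mu(z)\,d\mu(x)\leq C\ep.
\]
As $\ep$ is arbitrary, $\mu(X')=0$.

Take a diagonal subsequence along which Lemma \ref{lemchart}(c) holds for all the chosen charts. Outside a set of arbitrarily small measure, a $W^{1,1}$ function and its gradient coincide with a $C^1$ function and its gradient \cite[Section 6.6]{EG}. Combine this with the theorems of Lusin and Egorov. We can then cover almost all of $X$ by disjoint compact sets $X_j=\sigma_j(K_j)$, each taken from one chart, such that on $K_j$
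\begin{itemize}
\item $\sigma_j$ and $g$ are continuous,
\item each pair $(\phi_k\circ\sigma_j,v_k)$ is the restriction of a $C^1$ function and its differential,
\item the convergences in Lemma \ref{lemchart}(c) are uniform, and $K_j\subset O_i$ for large $i$.
\end{itemize}
So $(X,g,\mu)$ is a rectifiable Riemannian $n$-space. Since $\Phi_i\circ\sigma_{i,j}\to\sigma_j$ uniformly and the $X_j$ are disjoint, the images of $K_j$ and $K_{j'}$ in $M_i$ are eventually disjoint. By Lemma \ref{lemchart}(b), the integrand in \eqref{energy} is $|d\psi|_g^2$. This proves Theorem \ref{thmconv}. \qed

\section{Higher regularity of the limit space}\label{secRCD}

We prove Theorem \ref{thmRCD} by checking the hypotheses of Theorem \ref{thmAGS}. Let $\Delta$ and $P_t$ also denote the generator and the semigroup of $\EE$.\\

\noindent{\bf The Bochner inequality.} Let $u$ be a finite linear combination of the $\phi_k$. Let $\varphi=P_\tau\psi$, where $\tau>0$ and $\psi\geq0$ is continuous on $Z$. On $M_i$ put $u_i=u\circ\Phi_i$ and $\varphi_i=P_\tau(\psi\circ\Phi_i)\geq0$. By Bochner's formula and \eqref{bdry},
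\[
\frac12\int_{M_i}\Delta\varphi_i\,|\nab u_i|^2\geq\int_{M_i}\varphi_i\Big(\frac{(\Delta u_i)^2}n+g_i(\nab u_i,\nab\Delta u_i)+K|\nab u_i|^2\Big)-\|\psi\|_{L^\infty}\,\delta_i,
\]
where
\[
\delta_i=\|(\Ric-Kg_i)_-\|_{L^2}\|\nab u_i\|^2_{L^4}+\|\Theta_-\|_{L^3(\pr M_i)}\|\nab u_i\|^2_{L^3(\pr M_i)}.
\]
By Lemma \ref{lemhess}, $\delta_i\to0$. The eigenfunction expansions show that $\varphi_i-\varphi\circ\Phi_i$ and $\Delta\varphi_i-(\Delta\varphi)\circ\Phi_i$ tend to zero uniformly. So \eqref{joint} gives the inequality \eqref{BE} for these $u$ and $\varphi$.

It extends to all admissible $u$ by truncating the eigenfunction expansion. It extends to $\varphi=P_\tau\psi$ with $0\leq\psi\in L^2$ because $P_\tau$ and $\Delta P_\tau$ are bounded from $L^2$ to $L^\infty$. Letting $\tau\to0$ and using dominated convergence, we obtain it for all admissible $\varphi$.\\

\noindent{\bf The intrinsic distance.} Consider the family of $u\in D(\EE)$ with mean zero and $\Gamma(u)\leq1$. It is bounded in $L^2$, since $\la_2>0$. By \eqref{BL}, $|\Delta P_tu|\leq C_Kt^{-1/2}$ for $t\leq1$. Hence the continuous functions $P_tu$ converge uniformly as $t\to0$. So $u$ has a continuous representative, and
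\[
\|u-P_tu\|_{L^\infty}\leq C_K\sqrt t.
\]
The operator $P_t:L^2\to C(X)$ is compact, because its kernel is continuous. Our family is therefore precompact in $C(X)$, and $d$ is finite and continuous on $X\times X$.

By \eqref{BL}, each $\Gamma(\phi_k)$ is bounded, so $d$ separates points. As $X$ is compact, $d$ induces its topology. Theorem \ref{thmAGS} now shows that $(X,d,\mu)$ is an $\RCD(K,n)$ space with heat kernel $p_t$.\\

\noindent{\bf The measure.} Passing to the limit in Corollary \ref{corweyl}, we find that $(4\pi t)^{n/2}p_t(x,x)\to1$ in $L^1(\mu)$ as $t\to0$. So $k=n$ and $\vartheta=1$ almost everywhere in Theorem \ref{thmAHT}, and that theorem gives $\mu=\HH^n$. This proves Theorem \ref{thmRCD}. \qed

\appendix

\section{Results on $\RCD$ spaces}

The following results are used only in Section \ref{secRCD}. Let $X$ be a compact metrizable space with a finite measure $\mu$ of full support. Let $\EE$ be a strongly local Dirichlet form on $L^2(\mu)$ with carr\'e du champ $\Gamma$, generator $\Delta$, and conservative semigroup $P_t$. Assume that
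\begin{equation}\label{BE}
\frac12\int\Delta\varphi\,\Gamma(u)\,d\mu\geq\int\varphi\Big(\frac{(\Delta u)^2}n+\Gamma(u,\Delta u)+K\Gamma(u)\Big)d\mu
\end{equation}
for all $u,\varphi\in D(\Delta)$ with $\Delta u\in D(\EE)$, $\varphi\geq0$ and $\varphi,\Delta\varphi\in L^\infty$. By \cite[Corollary 2.3]{AGS}, there is then $c=c(n,K)>0$ such that
\begin{equation}\label{BL}
\Gamma(P_tu)+ct\,(\Delta P_tu)^2\leq e^{-2Kt}P_t\Gamma(u)\qquad(u\in D(\EE),\ 0<t\leq1).
\end{equation}

\begin{theorem}[\cite{AGS,EKS,CM}]\label{thmAGS}
Assume in addition that $P_t$ has a continuous kernel, that \eqref{dist} is a finite distance inducing the topology of $X$, and that every $u\in D(\EE)$ with $\Gamma(u)\leq1$ has a continuous representative. Then $(X,d,\mu)$ is an $\RCD(K,n)$ space whose heat semigroup is $P_t$.
\end{theorem}

The upper regularity of $\EE$ required in \cite{AGS} holds here, because the right-hand side of \eqref{BL} is continuous.

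\begin{theorem}[\cite{AHT,Honda}]\label{thmAHT}
Let $(X,d,\mu)$ be a compact $\RCD(K,n)$ space which is not a point. Up to a null set, $X$ is a disjoint union of Borel sets $R_k$, $1\leq k\leq n$, on which $\mu=\vartheta\HH^k$ with $0<\vartheta<\infty$ and
\[
\lim_{t\to0}(4\pi t)^{k/2}p_t(x,x)=\vartheta(x)^{-1}.
\]
If $\mu\ll\HH^n$, then $\mu$ is a constant multiple of $\HH^n$.
\end{theorem}

\end{document}
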